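\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Rem}[Def]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\genus}{genus}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\title{Minimal Surfaces of Unbounded Genus in Every Closed Three-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every closed Riemannian three-manifold contains connected embedded minimal surfaces of arbitrarily large genus and arbitrarily large Morse index. There is no genericity or curvature assumption. For each large $p$ we find disjoint minimal surfaces of total area $O(p^{1/3})$ and total genus at least $cp$. The proof adds to the area a small nonlocal term, which makes nearly parallel sheets attract each other close to degenerate stable surfaces. A local rigidity theorem, valid for any number of sheets, shows that the resulting min-max surfaces have multiplicity one.
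\end{abstract}

\maketitle

\section{Introduction}

The min-max method of Almgren and Pitts \cite{Pitts} produces a closed embedded minimal surface in every closed Riemannian three-manifold. Yau \cite{Yau} conjectured that there are always infinitely many minimal surfaces. This was proved for positive Ricci curvature in \cite{MN17}, for generic metrics in \cite{IMN}, and for all metrics by Song \cite{Song}. In the round sphere much more is true, since Lawson \cite{Lawson} found embedded minimal surfaces of every genus.\\

\textbf{Question:} Does every closed Riemannian three-manifold contain embedded minimal surfaces of infinitely many topological types?\\

What is known depends on whether the metric may be perturbed.\\

\noindent\textbf{$\bullet$ Generic metrics.}
For bumpy metrics, Chodosh--Mantoulidis \cite{CM} showed that the $p$-th Allen--Cahn min-max surface has multiplicity one, index $p$, and total genus at least of order $p$. Multiplicity one and the index formula in the Almgren--Pitts theory are due to Zhou \cite{Zhou} and Marques--Neves \cite{MN21}. Chu--Stern \cite{ChuStern} obtained unbounded genus with bounded area for generic metrics by doubling.\\

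\noindent\textbf{$\bullet$ Arbitrary metrics.}
Song's proof is by contradiction and gives no lower bound for genus or index. Stevens--Sun \cite{StevensSun} refined it to a dichotomy between unbounded area and uncountably many stable surfaces. Multiplicity one is false in this generality, by examples of Wang--Zhou \cite{WangZhou}. Approximation by bumpy metrics does not settle the question either. The approximating surfaces may collapse onto several copies of a degenerate stable surface, and their genus and index may be lost in the necks between the sheets.\\

We answer the question for all metrics. Below, surfaces are smooth, closed and embedded, and $|\Sigma|$ is the area of $\Sigma$.

\begin{Thm}\label{Thm_Genus}
Let $(M,g)$ be a closed Riemannian three-manifold. There are $c,C>0$ such that, for every large integer $p$, $M$ contains a connected two-sided minimal surface $\Sigma_p$ with
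\[
|\Sigma_p|\le Cp^{1/3},\qquad \genus(\Sigma_p)\ge c\,p^{2/3}|\Sigma_p|,\qquad \ind(\Sigma_p)\ge c\,p^{2/3}.
\]
In particular, $M$ contains minimal surfaces of arbitrarily large genus and Morse index.
\end{Thm}

This follows from a version of the index formula that holds for every metric. Let $\omega_p\le Cp^{1/3}$ be the $p$-width of $M$, and let $A_0>0$ be a lower bound for the area of surfaces in $M$ with mean curvature $|H|\le1$.

\begin{Thm}\label{Thm_Index}
For every $p\ge1$ and $A>\omega_p$ there is a finite, possibly empty, family of disjoint connected two-sided minimal surfaces $\Sigma_j\subset M$ with $\sum_j|\Sigma_j|\le A$ and
\[
\sum_j\ind(\Sigma_j)\le p+\frac{17A}{A_0},\qquad
\sum_j\big(\ind(\Sigma_j)+\nul(\Sigma_j)\big)\ge p-\frac{17A}{A_0}.
\]
\end{Thm}

For $A=\omega_p+1$ the error is $O(p^{1/3})$. In particular we obtain a proof of Yau's conjecture in dimension three that uses neither cylindrical ends nor a counting argument.

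Our starting point is the local rigidity theorem of Z.~Wang \cite[Theorem 1.2]{Wang}. It says that a thin neighborhood of a non-degenerate minimal hypersurface $\Sigma$ contains no other constrained minimal hypersurface with area between $|\Sigma|$ and $(2-\epsilon)|\Sigma|$. We need rigidity where both hypotheses fail: near degenerate stable surfaces, which need not be isolated, and for any number of sheets. We obtain it by changing the functional. Near these surfaces we add a weak short-range attraction, under which each sheet lies in a potential well of its own making. The attraction is switched off whenever a surface crosses the region.

Each component of a critical point is then of one of two kinds. Either it is minimal for the original metric, or it is a single strictly stable sheet in a well. A sheet of the second kind accounts for at most $17$ of the $p$ min-max parameters, and there are only $O(p^{1/3})$ of them. Dimension three enters through \cite{CM}, and through the fact that a neck between sheets at distance $D$ has tilt excess at least of order $D^2/\log(1/D)$.

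Penalizing the area by a function of finitely many integrals goes back to White's strong minimax theorem \cite{White94}. The foliations near degenerate stable surfaces are those of \cite{BBN,Song}.

\subsection*{Organization of the paper.}
Section \ref{Sec_Pre} states the results we quote. Section \ref{Sec_Str} describes a neighborhood of the set of degenerate stable surfaces, and Section \ref{Sec_Rigid} proves the local rigidity theorem. Section \ref{Sec_Minmax} constructs the modified functional and proves both main theorems. The tilt estimate is proved in the appendix.

\section{Preliminaries}\label{Sec_Pre}

\subsection{Notations}
We assume that $M$ is connected. We write
\begin{align*}
\ind,\ \nul\quad&\text{the index and nullity of a minimal surface or a critical point,}\\
\genus(\Sigma)\quad&\text{the genus, or the number of cross-caps if $\Sigma$ is not orientable,}\\
|\cdot|_1,\ |\cdot|_\infty\quad&\text{the $\ell^1$ and $\ell^\infty$ norms of a vector.}
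\end{align*}
The \emph{two-sided cover} of a connected surface is the surface itself if it is two-sided, and its unit normal bundle otherwise.

\begin{Def}
A connected minimal surface is \textbf{neutral} if its two-sided cover carries a positive Jacobi field. Equivalently, the first Jacobi eigenvalue of that cover is zero.
\end{Def}

\subsection{The Allen--Cahn functional}
Let $W(u)=\frac14(1-u^2)^2$ and $\sigma=\int_{-1}^1\sqrt{2W}$. For $u\in H^1(M)$ put
\[
E^g_\eps(u)=\frac1\sigma\int_M\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}\eps\Big)\,d\mathrm{vol}_g .
\]
Let $w$ generate the first $\ZZ_2$-cohomology of $(H^1(M)\setminus\{0\})/\pm$. Let $c_\eps(p)$ be the infimum of $\max_XE^g_\eps$ over compact symmetric sets $X\not\ni0$ with $w^p\neq0$ on $X/\pm$. Gaspar--Guaraco \cite{GG} proved that
\begin{equation}\label{Eq_Width}
\omega_p:=\limsup_{\eps\to0}c_\eps(p)\le C(M,g)\,p^{1/3}.
\end{equation}
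By \cite{Dey}, $\omega_p$ equals the Almgren--Pitts width, but we do not use this.

\begin{Thm}\label{Thm_AC}
Let $g_i\to\hat g$ smoothly and $\eps_i\to0$. Let $u_i$ be critical points of $E^{g_i}_{\eps_i}$ with bounded energy and index. After passing to a subsequence, the following hold.
\begin{enumerate}
\item There are finitely many disjoint connected $\hat g$-minimal surfaces $\Sigma_j$ and integers $n_j\ge1$ such that each of the two terms of the energy density converges weakly to $\frac12\mu$. Here $\mu$ is the $\hat g$-area measure of $\sum_jn_j\Sigma_j$.
\item If $\Sigma_j$ is not neutral for $\hat g$, then it is two-sided and $n_j=1$.
\item If no $\Sigma_j$ is neutral for $\hat g$, then for large $i$,
\[
\sum_j\ind(\Sigma_j)\le\ind(u_i),\qquad \ind(u_i)+\nul(u_i)\le\sum_j\big(\ind(\Sigma_j)+\nul(\Sigma_j)\big).
\]
\end{enumerate}
\end{Thm}

Part (1) is due to \cite{HT,TW,Guaraco}, and the first inequality in (3) to \cite{Gaspar,Hiesmayr}. Part (2) and the second inequality in (3) are \cite[Theorems 4.1 and 5.11]{CM}.

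\begin{Rem}
These references are written for a constant sequence $g_i$, while our $g_i$ will vary in a finite-dimensional family. Their proofs apply unchanged. They consist of interior estimates, whose constants depend on the metric only through bounds on finitely many derivatives, followed by a passage to the limit. In (2), for instance, the Jacobi field is the normalized difference of two sheets that solve the same equation in the same metric $g_i$.
\end{Rem}

We also use the standard index estimate for cohomological min-max \cite{LS,Chang}.

\begin{Lem}\label{Lem_Morse}
Let $F$ be smooth and bounded below on a Hilbert manifold. Suppose that $\{F\le b\}$ is complete, and that on this set $F$ satisfies the Palais--Smale condition and has Fredholm Hessians at its critical points. If a $\ZZ_2$-cohomology class of degree $p$ restricts nontrivially to a compact subset of $\{F<b\}$, then $F$ has a critical point with $F\le b$ and $\ind\le p\le\ind+\nul$.
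\end{Lem}

\subsection{Index and genus}
There is $C=C(M,g)$ such that every connected two-sided minimal surface satisfies
\begin{align}
\ind(\Sigma)+\nul(\Sigma)&\le C\big(|\Sigma|+\genus(\Sigma)\big),\label{Eq_EM}\\
\genus(\Sigma)&\le C\,|\Sigma|\,\big(1+\ind(\Sigma)\big).\label{Eq_Song}
\end{align}
The first inequality is due to Ejiri--Micallef \cite[Theorem 4.3]{EM}, applied to the orientation cover if necessary. The second is due to Song \cite{SongBetti}.

\section{A structure theorem near neutral surfaces}\label{Sec_Str}

From now on $A>0$ is fixed.

\begin{Def}
A \textbf{collar} is a regular Riemannian covering $\pi:\Gamma\times I\to N$ of an open set $N\subset M$, where $\Gamma$ is a closed connected surface and $I$ is an open interval, such that:
\begin{enumerate}
\item the lifted metric is $g=\ell^2dt^2+g_t$, and $\partial_t\log\sqrt{\det g_t}=a(t)\,\omega(x,t)$ for smooth functions $a$ and $\omega>0$;
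\item the deck group $G$ permutes the slices and acts faithfully on $I$ by maps $t\mapsto\pm t+n$, $n\in\ZZ$, which preserve $|a|$;
\item either $I$ is bounded, or $I=\RR$, $G$ is infinite and $a\equiv0$.
\end{enumerate}
Its \textbf{leaves} are the surfaces $\Gamma_t=\pi(\Gamma\times\{t\})$.
\end{Def}

The group $G$ is there only to allow one-sided leaves and fibrations. The slice at height $t$ has mean curvature $a\omega/\ell$, so $\Gamma_t$ is minimal exactly when $a(t)=0$. In that case the Jacobi operator sends $\ell$ to $a'\omega/\ell$. Hence $\Gamma_t$ is neutral exactly when $a(t)=a'(t)=0$.

\begin{Thm}\label{Thm_Str}
There are finitely many collars $\Gamma_k\times I_k\to N_k$ and invariant closed sets $Z_k\subset I_k$, compact modulo the deck group, such that:
\begin{enumerate}
\item $a=a'=0$ on $Z_k$, and $Z_k$ is a union of components of $\{a=0\}$;
\item every neutral surface of area at most $A$ is a leaf $\Gamma_z$ with $z\in Z_k$ for some $k$;
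\item no surface arises in this way from two different values of $k$.
\end{enumerate}
\end{Thm}

\begin{proof}
Let $\cN$ be the set of neutral surfaces whose two-sided cover has area at most $2A$, with the Hausdorff distance. These covers are stable, so their curvature is uniformly bounded \cite{Schoen}, and embeddedness orders nearby sheets. Thus every sequence in $\cN$ has a subsequence whose two-sided covers converge smoothly, as single graphs, to the two-sided cover of a minimal surface. The first eigenvalue passes to the limit, so $\cN$ is compact.\\

\noindent\textbf{$\bullet$ A collar around one surface.}
Let $\Gamma$ be the two-sided cover of a member of $\cN$. The kernel of its Jacobi operator is spanned by a function $\varphi>0$. By the implicit function theorem, the small normal graphs over $\Gamma$ with mean curvature in $\RR\varphi$ form a smooth curve $u_t=t\varphi+O(t^2)$, which we parametrize by $\int u_t\varphi=t\int\varphi^2$. These graphs foliate a neighborhood of $\Gamma$. In the one-sided case, uniqueness shows that the deck involution exchanges the graphs of $u_t$ and $u_{-t}$. Taking orthogonal trajectories as coordinate lines, we get a collar. All small minimal graphs lie on the curve, so all nearby members of $\cN$ are leaves.\\

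\noindent\textbf{$\bullet$ A collar around a component.}
An interval of minimal leaves consists of neutral surfaces whose two-sided covers have equal area. So a component $\cC$ of $\cN$ is a point, a closed arc or a circle, and one-sided members occur only at endpoints. Distinct members of $\cC$ are disjoint: moving one of them away from the other along $\cC$, a first contact would violate the strong maximum principle. Thus $\cC$ foliates a compact region.

If $\cC$ is a point, use the collar above. Otherwise attach to the region, at each two-sided endpoint, the outer half of a thin collar around that endpoint. The leaf space is a one-dimensional orbifold, with a mirror point at each one-sided leaf. Let $t$ be an arclength parameter on its universal cover, normalized so that the deck group has the required form. This gives a collar. Indeed $a\equiv0$ along $\cC$, where $\omega$ may be chosen freely, and near the endpoints $a$ and $\omega$ come from the first step. All members of $\cN$ near $\cC$ are leaves.\\

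\noindent\textbf{$\bullet$ Separation.}
Non-minimal leaves accumulate at each two-sided endpoint of $\cC$ from outside. So we may shrink the collar until its end leaves, if any, are close to $\cC$ and not minimal. The members of $\cN$ among its leaves then form a compact open subset of $\cN$. Finitely many such subsets cover $\cN$. Remove from each the union of the preceding ones, and let $Z_k$ be the set of heights of the remaining surfaces. These surfaces still form a compact open subset of $\cN$, hence a union of components of $\cN$. This gives (1)--(3).
\end{proof}

Fix these collars. We introduce a small parameter $\lambda$ with $1/\lambda\in\mathbb N$, and set
\begin{equation}\label{Eq_Scales}
K=\lambda^{1/2},\qquad h=\lambda^{10}.
\end{equation}
Until the proof of Theorem \ref{Thm_Genus}, constants $c,C$ may depend on $(M,g)$, $A$ and the collars, but not on $\lambda$ or $\eps$.

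\begin{Def}
A \textbf{block} of the $k$-th collar is a set $B=\pi(\Gamma_k\times T)$, where $T$ is a component of $\{|a|\le\lambda^2\}$ that meets $Z_k$.
\end{Def}

If points of such intervals $T$ converge as $\lambda\to0$, then $a$ vanishes between the limit and a point of $Z_k$. So the intervals $T$ shrink into $Z_k$. For small $\lambda$, each is a compact subinterval of $I_k$ or is all of $\RR$.

Since $a=a'=0$ on $Z_k$ and $|a''|\le C$, each $T$ has length at least $c\lambda$. Thus there are finitely many blocks. Taylor's formula on subintervals of length $c\lambda$ gives
\begin{equation}\label{Eq_Block}
|a'|\le C\lambda\ \text{ on }T,\qquad \operatorname{dist}(t,\partial T)\ge c\lambda\ \text{ if }t\in T\text{ and }|a(t)|\le\lambda^2/2.
\end{equation}

\begin{Lem}\label{Lem_Dich}
Given $\eta>0$, the following holds for small $\lambda$. Let $\Sigma$ be a connected surface with $|\Sigma|\le A$ and $|H|\le\lambda$. Suppose that $\Sigma$ meets a block $B$ of the $k$-th collar, but misses some leaf of $B$. Then $\Sigma$ is within Hausdorff distance $\eta$ of a leaf $\Gamma_z$ with $z\in Z_k$.
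\end{Lem}

\begin{proof}
Take counterexamples $\Sigma_i$ with $\lambda_i\to0$, all for the same collar. Let $\tilde\Sigma_i$ be the preimage of $\Sigma_i$ in $\Gamma\times I$. Choose heights $t_i',t_i''\in T_i$ such that $\tilde\Sigma_i$ misses the first and attains the second. Using $G$, we may assume that both stay bounded. After passing to a subsequence they converge to $t',t''$, and by symmetry we may assume $t_i'<t_i''$. Then $[t',t'']\subset Z_k$.

The surfaces $\tilde\Sigma_i\cap\{t>t_i'\}$ have no boundary in $\Gamma\times I$. By Allard's compactness theorem they subconverge to a stationary integral varifold $V$, and by monotonicity the supports converge locally in Hausdorff distance. The minimum $z$ of $t$ on the support of $V$ lies in $[t',t'']$, so $\Gamma\times\{z\}$ is minimal. By the strong maximum principle \cite[Theorem 4]{White10}, near this slice $V$ is a multiple of it.

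Hence for large $i$ some component of $\tilde\Sigma_i$ is compact, and these components converge to $\Gamma\times\{z\}$. Since $\Sigma_i$ is connected, it is the image of that component. So $\Sigma_i\to\Gamma_z$, a contradiction.
\end{proof}

\section{A local rigidity for surfaces with many sheets}\label{Sec_Rigid}

Throughout this section we work in $\Gamma\times I$ for one of the collars, and $T$ is the interval of a block.

\begin{Thm}\label{Thm_Rigid}
Given $C_1,c_1>0$, there is $\eta_0>0$ such that the following holds for small $\lambda$. Let $\phi=\phi(t)$ satisfy
\begin{equation}\label{Eq_Phi}
|\phi|\le1,\qquad|\phi^{(j)}|\le C_1Kh^{2-j}\quad(1\le j\le4).
\end{equation}
Let $\Sigma\subset\Gamma\times I$ be a connected closed surface which is minimal for $e^\phi g$ and meets $\Gamma\times T$. Assume $|\Sigma|\le2A$ and $\osc_\Sigma t\le\eta_0$, and let $t_0\in t(\Sigma)$.
\begin{enumerate}
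\item We have $\osc_\Sigma t\le K^{1/2}h$ and $|a(t_0)|\le CKh$.
\item If moreover $\phi''\ge c_1K$ on $\{|t-t_0|\le h/4\}$, then $\Sigma$ is a graph over $\Gamma$ and is strictly stable for $e^\phi g$.
\end{enumerate}
\end{Thm}

\begin{proof}
(1) Put $D=\osc_\Sigma t$ and $\tau=\ell^2|\nabla^\Sigma t|^2$. Thus $\tau$ is the squared sine of the angle between $\Sigma$ and the slices. The Lie derivative of $g$ along $\partial_t$ has no mixed terms, so
\[
\dv_\Sigma\partial_t=a\omega+O(\tau).
\]
The surface is critical for $\int e^\phi$. Its first variation along $\psi(t)\partial_t$ gives
\begin{equation}\label{Eq_FV}
\int_\Sigma e^\phi\Big(\psi'\tau+\psi\big(a\omega+\phi'+O(\tau)\big)\Big)=0.
\end{equation}
Choose $\bar t$ with $\int_\Sigma e^\phi\omega\,(t-\bar t)=0$, and take $\psi=t-\bar t$. We may then replace $a$ by $a-a(\bar t)$ in \eqref{Eq_FV}. By \eqref{Eq_Block}, $|a'|\le C(\lambda+D)$ on $t(\Sigma)$. For small $\eta_0$ the term $\psi\,O(\tau)$ is absorbed, and
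\begin{equation}\label{Eq_Tilt}
\int_\Sigma\tau\le C\big((\lambda+D)D^2+KhD\big).
\end{equation}

The $g$-mean curvature of $\Sigma$ is at most $CKh\le1$. If $D>0$, Lemma \ref{Lem_Log} bounds the left side of \eqref{Eq_Tilt} below by $cD^2/\log(1/D)$. Decreasing $\eta_0$ to absorb the term $D^3$, we get
\[
\frac{c}{\log(1/D)}\le\lambda+\frac{Kh}{D}.
\]
If $D>K^{1/2}h$, the left side is at least $c/\log(1/\lambda)$ and the right side is at most $2\lambda^{1/4}$. This is impossible for small $\lambda$, so $D\le K^{1/2}h$.

Now take $\psi=1$ in \eqref{Eq_FV}. With \eqref{Eq_Tilt} this gives $|\int_\Sigma e^\phi a\omega|\le CKh$. Since $|\Sigma|\ge c$ and $\osc_\Sigma a\le C\lambda D$, we obtain $|a(t_0)|\le CKh$.\\

(2) Write $\phi(t)=Kh^2\Phi((t-t_0)/h)$. The derivatives of $\Phi$ of orders one to four are bounded by $C_1$, and $\Phi''\ge c_1$ on $[-\frac14,\frac14]$. The graph $\{t=u(x)\}$ has area
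\[
\int_\Gamma e^{\phi(u)}\sqrt{1+\ell^2|du|^2_{g_u}}\;d\mathrm{vol}_{g_u}
\]
in the metric $e^\phi g$. Put $u=t_0+hv$, and divide the Euler--Lagrange operator by $he^{\phi(u)}d\mathrm{vol}_{g_u}$. On the unit ball of $C^{2,1/2}(\Gamma)$ the result has the form
\[
\cM(v)=Pv+K\Phi'(v)+b+r(v),
\]
where
\[
Pv=-\dv_{g_{t_0}}\big(\ell(\cdot,t_0)^2\nabla v\big),\qquad b=h^{-1}a(t_0)\,\omega(\cdot,t_0).
\]
By (1), $\|b\|_{C^{1/2}}\le CK$. The remainder $r$ consists of the variation of $h^{-1}a\omega$ with $v$, and of terms that carry a factor $h$. By \eqref{Eq_Block}, $r$ and its derivative are bounded by $C\lambda$ as maps into $C^{1/2}(\Gamma)$.

The operator $P$ is invertible on functions of mean zero. So for $|s|\le\frac18$ the contraction principle gives a function $v_s$ of mean $s$ for which $\cM(v_s)$ is a constant $\kappa(s)$, and
\[
v_s=s+O(K),\qquad \partial_sv_s=1+O(K)\qquad\text{in }C^{2,1/2}(\Gamma).
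\]
Differentiating in $s$ and averaging over $\Gamma$ gives $\kappa'(s)\ge c_1K/2-C\lambda>0$.

The graphs of $t_0+hv_s$ foliate a region that contains $\Sigma$, by (1). The mean curvature of the graph with parameter $s$ has the sign of $\kappa(s)$. Let $s_1\le s_2$ be the extreme values of $s$ on $\Sigma$. The maximum principle gives $\kappa(s_1)\ge0\ge\kappa(s_2)$. Since $\kappa$ is strictly increasing, $s_1=s_2$, and $\Sigma$ is one of the graphs. Finally, the linearization of $\cM$ there sends the positive function $\partial_sv_s$ to $\kappa'(s)>0$. Hence $\Sigma$ is strictly stable.
\end{proof}

\section{Min-max with attraction}\label{Sec_Minmax}

\subsection{The attraction}
We define test functions $f_i$ on $M$, and a function $\Psi$ of variables $\zeta_i$ which stand for the integrals of the $f_i$ over a surface.

Fix a smooth even function $\gamma\ge0$, positive exactly on $(-1,1)$, and let $\beta=\gamma*(1-|\cdot|)_+$. Then $\beta$ is supported in $[-2,2]$, and
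\begin{equation}\label{Eq_Beta}
\beta''(y)=\gamma(y+1)-2\gamma(y)+\gamma(y-1).
\end{equation}
Scale $\gamma$ so that $\beta\ge1$ on $[-\frac32,\frac32]$. Fix a smooth $\theta:\RR\to[0,1]$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Fix an integer $J>A/A_0$. A number $q\in(\frac12,1)$, independent of $\lambda$, will be chosen in \eqref{Eq_q}.

Let $B=\pi(\Gamma\times T)$ be a block, and let $G_B\subset G$ be the stabilizer of $T$. It preserves $h\ZZ$, so it acts on the integers $s$ through $t=hs$. We attach two kinds of test functions to $B$.\\

\noindent\textbf{$\bullet$ Wells.}
Let $S_B$ be the set of $s\in\ZZ$ such that $[h(s-2),h(s+2)]$ lies in the interior of $T$. For $s\in S_B$, let $f_s$ be the function supported in $B$ whose lift to $\Gamma\times T$ is $\sum_{\iota\in G_B}\beta(t/h-\iota s)$. If $\mu$ is a measure on $M$ with lift $\tilde\mu$, then
\[
\int f_s\,d\mu=\int\beta(t/h-s)\,d\tilde\mu.
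\]
There is one function $f_s$ and one variable $\zeta_s$ for each $G_B$-orbit. We regard $(\zeta_s)$ as an invariant sequence which vanishes outside $S_B$. Let $G_s$ be the stabilizer of $s$, and put
\[
\theta_s=\theta\Big(\frac8{A_0}\sum_{|j|\le3}\zeta_{s+j}\Big),\qquad
m_s=\theta_s\zeta_s,\qquad
c_s=-\sum_{s'\in\ZZ}q^{|s-s'|}m_{s'},
\]
\[
\Psi_B=\frac{Kh^2}{2}\sum_{s\in S_B/G_B}\frac{m_sc_s}{|G_s|}.
\]
Thus $\Psi_B$ is an attractive pair interaction of range comparable to $h$. The factors $\theta_s$ make it locally independent of the variables that are far from the surface.\\

\noindent\textbf{$\bullet$ Switch.}
Choose functions $f_{B,1},\dots,f_{B,J}:M\to[0,1]$ which are supported in the interior of $B$ and constant on leaves. We require each to equal $1$ within $t$-distance $\lambda^2$ of some leaf, and to have $j$-th $t$-derivative at most $C\lambda^{-2j}$. We also require their supports to be at $t$-distance at least $\lambda^2$ from each other. There is room for this because $T$ has length at least $c\lambda$. With corresponding variables $\zeta_{B,j}$, put
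\[
\chi_B=1-\prod_{j=1}^J\theta\big(\lambda^{-5}\zeta_{B,j}\big).
\]

List all test functions of all blocks as $(f_i)$. Blocks of one collar are disjoint, so $\sum_if_i\le C$. Define
\[
\Psi=\sum_B\chi_B\Psi_B,\qquad \phi_\zeta=\sum_i\partial_i\Psi(\zeta)\,f_i .
\]
We only use $\zeta$ with $|\zeta|_1\le C$. There $\sum_B|\Psi_B|$ and all first and second partial derivatives of each $\Psi_B$ are at most $CKh^2$. Each derivative of $\chi_B$ costs a factor $C\lambda^{-5}$. Hence
\begin{equation}\label{Eq_Small}
|\Psi|+\max_i|\partial_i\Psi|+\max_{i,j}|\partial_i\partial_j\Psi|\le C\lambda^{10}.
\end{equation}

Write $\phi_\zeta=\sum_k\phi_k$, where $\phi_k$ comes from the blocks of the $k$-th collar. The lift of $\phi_k$ is a function of $t$. The wells contribute at most $CKh^{2-j}$ to its $j$-th derivative. The switches contribute at most $CKh^2\lambda^{-5-2j}$, which is smaller when $j\ge1$. So $\phi_k$ satisfies \eqref{Eq_Phi} with $C_1$ independent of $\lambda$.

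\subsection{Structure of critical surfaces}

\begin{Thm}\label{Thm_Crit}
The following holds for small $\lambda$. Let $\Sigma_j$ be disjoint connected surfaces and $n_j\ge1$ integers, with $\sum_jn_j|\Sigma_j|\le A$. Let $\mu$ be the $\hat g$-area measure of $\sum_jn_j\Sigma_j$. Suppose that each $\Sigma_j$ is $\hat g$-minimal, and that
\[
\hat g=e^{\phi_\zeta}g,\qquad \zeta_i=\int f_i\,d\mu,\qquad |\zeta|_1\le C.
\]
Then each $\Sigma_j$ is of one of two kinds:
\begin{enumerate}
\item[(a)] \textbf{free}: $\hat g=g$ near $\Sigma_j$, and $\Sigma_j$ is not neutral;
\item[(b)] \textbf{trapped}: the two-sided cover of $\Sigma_j$ is strictly stable for $\hat g$.
\end{enumerate}
Moreover, in a neighborhood of $\zeta$ the function $\Psi$ depends on at most $17A/A_0$ of its variables.
\end{Thm}

\begin{proof}
The $g$-mean curvature of each $\Sigma_j$ is at most $CKh\le\lambda$. In particular there are at most $A/A_0$ components. Call a block \emph{crossed} if some $\Sigma_j$ meets all of its leaves. Call $\Sigma_j$ trapped if it meets a block that is not crossed, and free otherwise.\\

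\noindent\textbf{$\bullet$ Crossed blocks are switched off.}
If $B$ is crossed, the monotonicity formula gives $\zeta_{B,j}\ge c\lambda^4>2\lambda^5$ for every $j$. So $\chi_B\equiv0$ near $\zeta$, and $B$ contributes nothing to $\phi_\zeta$.

It follows that $\hat g=g$ near each free component $\Sigma$. Suppose that such a $\Sigma$ were neutral. By Theorem \ref{Thm_Str} it would be a leaf of some block $B$, and $B$ would be crossed because $\Sigma$ is free. The component crossing $B$ would meet $\Sigma$, hence equal $\Sigma$. But one leaf does not meet the others. This proves (a).\\

\noindent\textbf{$\bullet$ Trapped components are thin.}
Let $\Sigma$ meet an uncrossed block $B=\pi(\Gamma\times T)$ of the $k$-th collar. By Lemma \ref{Lem_Dich}, $\Sigma$ is as close as we wish to a leaf $\Gamma_z$ with $z\in Z_k$. By Theorem \ref{Thm_Str}(3) and compactness, it is not close to a leaf given by $Z_{k'}$ for $k'\ne k$. By Lemma \ref{Lem_Dich} again, $\Sigma$ crosses every block of another collar that it meets. Therefore $\phi_\zeta=\phi_k$ near $\Sigma$.

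Let $\tilde\Sigma$ be a component of the preimage of $\Sigma$ that meets $\Gamma\times T$. It is compact and covers $\Sigma$ at most twice. Fix $t_0\in t(\tilde\Sigma)\cap T$. Theorem \ref{Thm_Rigid}(1) and \eqref{Eq_Block} give
\begin{equation}\label{Eq_Thin}
\osc_{\tilde\Sigma}t\le K^{1/2}h,\qquad \operatorname{dist}(t_0,\partial T)\ge c\lambda.
\end{equation}
In particular $\Sigma\subset B$, and $B$ is the only uncrossed block that $\Sigma$ meets. Since the $\hat g$-area of $\tilde\Sigma$ is at least $A_0/2$,
\begin{equation}\label{Eq_Occ}
\zeta_s\ge A_0/2\qquad\text{whenever }|s-t_0/h|\le5/4.
\end{equation}

\noindent\textbf{$\bullet$ Uncrossed blocks are switched on.}
Let $B$ be uncrossed. By \eqref{Eq_Thin}, each component meets the support of at most one $f_{B,j}$. Since $J>A/A_0$, some $\zeta_{B,j}$ is zero. So $\chi_B\equiv1$ near $\zeta$.

If $\zeta_s>0$, then $s$ is within $2+K^{1/2}$ of $t_0/h$ for some lifted trapped component. By \eqref{Eq_Occ}, $\theta_s\equiv1$ near $\zeta$. Hence, at $\zeta$, we have $m_s=\zeta_s$ and $dm_s=\theta_s\,d\zeta_s$ for every $s$. The kernel $q^{|s-s'|}$ is symmetric and $G_B$-invariant, so $\partial\Psi_B/\partial\zeta_s=Kh^2\theta_sc_s/|G_s|$. On $\Gamma\times T$ this gives
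\begin{equation}\label{Eq_Pot}
\phi_k(t)=Kh^2\sum_{s\in S_B}\theta_sc_s\,\beta(t/h-s),\qquad c_s=-\sum_{s'}q^{|s-s'|}\zeta_{s'}.
\end{equation}

\noindent\textbf{$\bullet$ Each trapped component lies in a convex well.}
Let $\tilde\Sigma$ and $t_0$ be as above. By \eqref{Eq_Thin} and \eqref{Eq_Occ}, every $s$ with $|s-t_0/h|\le9/4$ lies in $S_B$ and has $\theta_s=1$. For $|t-t_0|\le h/4$, \eqref{Eq_Beta} and \eqref{Eq_Pot} therefore give
\[
\phi_k''(t)=K\sum_s(c_{s+1}-2c_s+c_{s-1})\,\gamma(t/h-s),
\]
and only indices with $|s-t_0/h|\le5/4$ contribute. For these,
\[
c_{s+1}-2c_s+c_{s-1}=2(1-q)\zeta_s-(1-q)^2\sum_{s'\ne s}q^{|s-s'|-1}\zeta_{s'}.
\]
For small $\lambda$ the last sum is at most $C_0A$, where $C_0$ depends only on $\beta$. Indeed, the supports of the functions $\beta(t/h-s')$ have bounded overlap, a reflection in $G_B$ at most doubles the mass, and translations in $G_B$ move indices by multiples of $1/h$. We choose $q$ so that
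\begin{equation}\label{Eq_q}
C_0(1-q)A\le A_0/2.
\end{equation}
By \eqref{Eq_Occ}, the second difference of $c_s$ is then at least $(1-q)A_0/2$. Hence $\phi_k''\ge c_1K$ on $\{|t-t_0|\le h/4\}$, with $c_1>0$ independent of $\lambda$.

By Theorem \ref{Thm_Rigid}(2), $\tilde\Sigma$ is two-sided and strictly stable. It covers the two-sided cover of $\Sigma$, which proves (b).\\

\noindent\textbf{$\bullet$ Counting variables.}
Near $\zeta$, $\Psi$ is the sum of the $\Psi_B$ over uncrossed blocks. In such a block, $m_s\equiv0$ near $\zeta$ unless $|s-t_0/h|<5+K^{1/2}$ for some lifted trapped component. Each $m_s$ depends only on $\zeta_{s-3},\dots,\zeta_{s+3}$. So only variables $\zeta_{s'}$ with $|s'-t_0/h|<8+K^{1/2}$ occur. Modulo $G_B$, there are at most $17$ of them for each trapped component.
\end{proof}

\subsection{Min-max construction}

\begin{proof}[Proof of Theorem \ref{Thm_Index}]
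Put $\delta=(A-\omega_p)/4$. We fix $\lambda$ small, and afterwards let $\eps\to0$.\\

\noindent\textbf{$\bullet$ The functional.}
For $|\xi|_\infty\le1$ let $g_\xi=\exp(\sum_i\xi_if_i)\,g$, and
\begin{equation}\label{Eq_Y}
Y_i(u,\xi)=\frac{\partial}{\partial\xi_i}E_\eps^{g_\xi}(u)
=\frac1\sigma\int_Mf_i\Big(\frac12\cdot\frac\eps2|\nabla u|_{g_\xi}^2+\frac32\cdot\frac{W(u)}\eps\Big)\,d\mathrm{vol}_{g_\xi}.
\end{equation}
Let $\cU=\{u\in H^1(M):E_\eps^g(u)<2A\}$. For $u\in\cU$ we have $|Y|_1\le C$, and $\partial_\xi Y$ has norm at most $C$ from $\ell^\infty$ to $\ell^1$. By \eqref{Eq_Small}, the map $\xi\mapsto\nabla\Psi(Y(u,\xi))$ is a contraction of the unit cube. Its fixed point $\xi(u)$ is smooth and even in $u$, and $|\xi(u)|_\infty\le C\lambda^{10}$. Put $\zeta(u)=Y(u,\xi(u))$ and
\[
F_\eps(u)=E_\eps^{g_{\xi(u)}}(u)-\xi(u)\cdot\zeta(u)+\Psi(\zeta(u)).
\]
Then $F_\eps$ differs from both $E_\eps^g$ and $E^{g_{\xi(u)}}_\eps$ by at most $C\lambda^{10}$.

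Because $\zeta=\partial_\xi E_\eps^{g_\xi}$ and $\xi=\nabla\Psi(\zeta)$, the derivatives of $\xi$ and $\zeta$ cancel in $DF_\eps$. Thus
\begin{equation}\label{Eq_DF}
DF_\eps(u)=DE_\eps^{g_\xi}(u)\big|_{\xi=\xi(u)}.
\end{equation}
Differentiating once more,
\begin{equation}\label{Eq_Hess}
D^2F_\eps(u)[v,\cdot]=D^2E_\eps^{g_\xi}(u)[v,\cdot]\big|_{\xi=\xi(u)}\qquad\text{for }v\in\ker D\xi(u).
\end{equation}

\noindent\textbf{$\bullet$ A critical point.}
The set $\{F_\eps\le A-2\delta\}$ is closed and bounded in $H^1(M)$. For small $\eps$ it does not contain $0$. Along a Palais--Smale sequence the parameters $\xi(u)$ subconverge, so by \eqref{Eq_DF} the Palais--Smale condition follows from that of the Allen--Cahn functional. By \eqref{Eq_Hess}, the Hessians are finite-rank perturbations of Fredholm operators.

For small $\eps$, the definition of $\omega_p$ provides a compact symmetric subset of $\{F_\eps<A-2\delta\}$ on whose quotient $w^p\ne0$. Apply Lemma \ref{Lem_Morse} on $\cU/\pm$. We get a critical point $u_\eps$ of $F_\eps$ with
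\begin{equation}\label{Eq_p}
F_\eps(u_\eps)\le A-2\delta,\qquad \ind_{F_\eps}(u_\eps)\le p\le\ind_{F_\eps}(u_\eps)+\nul_{F_\eps}(u_\eps).
\end{equation}
By \eqref{Eq_DF}, $u_\eps$ is a critical point of the Allen--Cahn functional of the metric $g_{\xi(u_\eps)}$. By \eqref{Eq_Hess}, its index for that functional is at most $p$ plus the number of test functions. This bound does not depend on $\eps$.\\

\noindent\textbf{$\bullet$ The limit.}
Along a sequence $\eps\to0$ we have $\xi(u_\eps)\to\xi$ and $\zeta(u_\eps)\to\zeta$, with $\xi=\nabla\Psi(\zeta)$. The metrics converge smoothly to $\hat g=e^{\phi_\zeta}g$. Theorem \ref{Thm_AC}(1) gives a limit $\sum_jn_j\Sigma_j$ of $\hat g$-area at most $A-\delta$, and so of $g$-area at most $A$. By the equipartition of energy in \eqref{Eq_Y}, $\zeta_i=\int f_i\,d\mu$.

Theorem \ref{Thm_Crit} now applies, and shows that no $\Sigma_j$ is neutral for $\hat g$. By Theorem \ref{Thm_AC}(2), all components are two-sided and have multiplicity one. The trapped ones have index and nullity zero. The free ones are minimal for $g$, with the same index and nullity for $g$ as for $\hat g$.

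Near $\zeta$, $\Psi$ depends on at most $17A/A_0$ variables. Since $\xi(u)=\nabla\Psi(\zeta(u))$, the rank of $D\xi(u_\eps)$ is at most $17A/A_0$ for small $\eps$ in our sequence. By \eqref{Eq_Hess}, the two Hessians agree on a subspace of at most this codimension. So their indices differ by at most $17A/A_0$, and so do their values of $\ind+\nul$. Combining this with \eqref{Eq_p} and Theorem \ref{Thm_AC}(3), we see that the free components satisfy the conclusion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Genus}]
Here constants depend only on $(M,g)$. Apply Theorem \ref{Thm_Index} with $A=\omega_p+1$, which is at most $Cp^{1/3}$ by \eqref{Eq_Width}. For large $p$, \eqref{Eq_EM} gives
\[
\frac p2\le C\sum_j\big(|\Sigma_j|+\genus(\Sigma_j)\big).
\]
Hence $\sum_j\genus(\Sigma_j)\ge cp$, while $\sum_j|\Sigma_j|\le Cp^{1/3}$. Some component therefore satisfies $\genus(\Sigma_j)\ge cp^{2/3}|\Sigma_j|$. By \eqref{Eq_Song}, its index is at least $cp^{2/3}$ for large $p$.
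\end{proof}

\begin{Rem}
The proof does not extend directly to hypersurfaces of dimension $n\ge3$. Apart from its use of \cite{CM}, it needs the logarithm in Lemma \ref{Lem_Log}. In higher dimensions a catenoidal neck of height $D$ has tilt excess of order $D^n$, which is too small to be excluded by \eqref{Eq_Tilt}. We also do not know whether, for every metric, one component can be chosen with genus at least $cp$.
\end{Rem}

\appendix
\section{A lower bound for the tilt}

The following height estimate is a consequence of the monotonicity formula, of a familiar type. The constant depends only on $A$ and on a compact part of the collar.

\begin{Lem}\label{Lem_Log}
Let $\Sigma$ be a connected closed surface in a fixed compact subset of $\Gamma\times I$, with $|H|\le1$ and $|\Sigma|\le2A$. If $D=\osc_\Sigma t\in(0,\frac12)$, then
\[
\int_\Sigma|\nabla^\Sigma t|^2\ge\frac{cD^2}{\log(1/D)}.
\]
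\end{Lem}

When $I=\RR$ we apply this after a deck transformation.

\begin{proof}
Embed a neighborhood of the compact set isometrically in a Euclidean space, and let $B_r(x)$ denote Euclidean balls. There $\Sigma$ has bounded mean curvature. So $cr^2\le|\Sigma\cap B_r(x)|\le Cr^2$ for $x\in\Sigma$ and $r\le1$. For a $C^1$ function $f\ge0$ and $0<\rho\le1$, the weighted monotonicity formula \cite[\S18]{Simon} gives
\[
\frac1{\rho^2}\int_{\Sigma\cap B_\rho(x)}f\le C\int_\Sigma f+C\int_\rho^1\frac1{r^2}\int_{\Sigma\cap B_r(x)}|\nabla^\Sigma f|\,dr.
\]
By Fubini's theorem, Cauchy--Schwarz and the upper area bound, the last term is at most
\[
C\int_{\Sigma\cap B_1(x)}\frac{|\nabla^\Sigma f|(y)}{\max\{|y-x|,\rho\}}\,dy\le C\Big(\log\frac2\rho\Big)^{1/2}\Big(\int_\Sigma|\nabla^\Sigma f|^2\Big)^{1/2}.
\]

Let $L$ be a large integer and $d=D/(4L)$. Since $\Sigma$ is connected, it contains points $x_1,\dots,x_L$ whose heights are $4d$ apart. Let $f_j$ be a function of $t$ with values in $[0,1]$ and slope at most $2/d$. We take it equal to $1$ within $d$ of $t(x_j)$, and equal to $0$ beyond distance $2d$. Then $\sum_jf_j\le1$, so $\int_\Sigma f_j\le2A/L$ for some $j$.

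With $\rho=cd$ we have $f_j=1$ on $\Sigma\cap B_\rho(x_j)$. Therefore
\[
c\le\frac{CA}{L}+\frac Cd\Big(\log\frac2\rho\Big)^{1/2}\Big(\int_\Sigma|\nabla^\Sigma t|^2\Big)^{1/2}.
\]
The constants here do not depend on $L$. Fix $L$ so large that the first term on the right is at most $c/2$. Then $d$ and $\rho$ are comparable to $D$, and the lemma follows.
\end{proof}

\end{document}
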